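\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\mbbC}{\mathbb{C}}
\newcommand{\mbbQ}{\mathbb{Q}}
\newcommand{\mbbZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\overline{\nu}}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Vect}{Vec}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Finite quotients of free products of fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
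We study when a free product of fusion categories can be approximated by fusion categories. Using an averaged Frobenius-Schur indicator, we prove that the free product of two nontrivial pseudo-unitary fusion categories is residually finite if and only if both are pointed. Likewise, a free composition of subfactors can be a limit of finite depth subfactors only if it is of group type.
\end{abstract}

\maketitle

\section{Introduction}

The free product of two finite groups is residually finite. In other words, two finite groups can be placed inside a third so that no short relation holds between them. Fusion categories generalize finite groups, and they also have free products. It is natural to ask which pairs of fusion categories can be placed inside a third with no short relation between them.

This problem first arose for subfactors. Two inclusions $N\subset P$ and $P\subset M$ can be composed in many ways. The composition with the fewest relations is the free composition of Bisch and Jones \cite{BJ1,BJ2}, which has infinite depth. Bisch and Haagerup \cite{BH} studied the compositions $P^H\subset P\subset P\rtimes K$ of group type. These are governed by the quotients of $H*K$, so in this case the free composition is a limit of compositions of finite depth. In 1994 they asked whether a similar sequence exists for the subfactors $A_3$ and $A_4$, at index $3+\sqrt5$.

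Liu \cite{Liu} showed that it does not, by classifying the compositions of $A_3$ with $A_4$ and of $A_4$ with $A_4$. Independent partial results were found by Izumi, Morrison, and Penneys \cite{IMP}, and He and Liu \cite{HeLiu} have recently studied composites of the Fibonacci category with pointed categories. All of this work concerns the Fibonacci category. To our knowledge the problem has remained open for other factors, even for $A_3$ and $A_5$. That composition has index $6$, where the composite subfactors were left aside in the classification \cite{LMP}.

In this paper we solve the problem for all pseudo-unitary fusion categories, and hence for all unitary ones. The free product of two nontrivial such categories is residually finite exactly when both are pointed. The obstruction is uniform: if two nontrivial objects of a pseudo-unitary fusion category are not both sums of invertible objects, then they satisfy a relation whose length is bounded in terms of their dimensions alone. In contrast to \cite{Liu}, we do not list the finite composites of any given pair, and our bound is not explicit.

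The method is suggested by Bruillard's classification of rank 4 premodular categories \cite{Br}. There the second Frobenius-Schur indicator is written in terms of a sum over twists, and the integrality of that sum eliminates all but one member of an infinite family of fusion rules. We use the corresponding sums for the indicators $\nu_b$ of all degrees $b$ prime to the Frobenius-Schur exponent. Each is an integer, and each is a positive trace on the Grothendieck ring. Their average $\bn$ satisfies
\begin{align*}
0\le\bn(W)\le\frac{2\FPdim(W)}{k^{1/3}}\quad\text{if }\Hom(\one,W^{\otimes n})=0\text{ for }1\le n\le k.
\end{align*}
This estimate does not involve the size of the ambient category.

We first collect the facts that we need about fusion categories, freeness, and determinants. The averaged indicator is then constructed and the estimate above is proved. Next we apply it to free products. The last section gives the consequences for subfactors and for semisimple Hopf algebras.

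\section{Preliminaries}

All fusion categories are over $\mbbC$, and our general reference is \cite{ENO}. A fusion category is \textit{pointed} if all of its simple objects are invertible. It is \textit{pseudo-unitary} if the squared norm of each simple object $X$ is $\FPdim(X)^2$. A pseudo-unitary category has a spherical structure in which the dimension $d_X$ equals $\FPdim(X)$, and we always use this structure. Unitary fusion categories are pseudo-unitary, as are the module and comodule categories of semisimple Hopf algebras \cite[Section 8]{ENO}.

\subsection{The Grothendieck ring}
Let $\mcC$ be a pseudo-unitary fusion category. Duality defines an involution $*$ on the Grothendieck ring $K(\mcC)$. The algebra $K(\mcC)\otimes\mbbC$ is then a finite dimensional $C^*$-algebra in which an object $W$ has norm $d_W$. The multiplicity of $\one$ is a faithful tracial state $\tau$, so
\begin{equation}\label{Codegrees}
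\tau=\sum_E\frac{\chi_E}{f_E},\qquad f_E>0.
\end{equation}
Here $E$ runs over the irreducible representations of $K(\mcC)\otimes\mbbC$, and $\chi_E$ is the character of $E$. The numbers $f_E$ are the \textit{formal codegrees}. An automorphism $\sigma$ of $\overline{\mbbQ}$ permutes the representations, with $\chi_{\sigma E}=\sigma\circ\chi_E$ on $K(\mcC)$. Since $\tau$ is integer valued on $K(\mcC)$, we have $f_{\sigma E}=\sigma(f_E)$. In particular every conjugate of $f_E$ is positive.

\subsection{The Drinfeld center}
The center $\mcZ(\mcC)$ is a modular category whose Gauss sums equal $\dim\mcC$ \cite{Mu}. Let $F:\mcZ(\mcC)\to\mcC$ be the forgetful functor. We write $s$ for the $S$-matrix of $\mcZ(\mcC)$ divided by $\dim\mcC$, and $t$ for the diagonal matrix of the twists $\theta_Y$. The unit object has label $0$, so that $s_{0Y}=d_Y/\dim\mcC$. The order $e$ of $t$ is the \textit{Frobenius-Schur exponent} of $\mcC$.

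By \cite[Theorems 2.5 and 2.13]{O3}, for each $E$ there is a simple object $Z_E$ of $\mcZ(\mcC)$ such that
\begin{equation}\label{Ostrik}
\theta_{Z_E}=1,\qquad s_{0Z_E}=\frac1{f_E},\qquad F(Y)\text{ acts on }E\text{ by }\frac{s_{YZ_E}}{s_{0Z_E}}
\end{equation}
for every simple object $Y$ of $\mcZ(\mcC)$.

We also need the Galois symmetry of \cite[Theorem II]{DLN}, which rests on the congruence subgroup theorem of \cite{NS3}. The entries of $s$ lie in $\mbbQ(\zeta_e)$. Let $ab\equiv1\pmod e$, and let $\sigma_a$ be the automorphism $\zeta_e\mapsto\zeta_e^a$. Then
\begin{equation}\label{Galois}
\sigma_a(s)=t^ast^bst^a,
\end{equation}
and $\sigma_a(s)s^{-1}$ is a signed permutation matrix.

\subsection{Freeness}
Let $X_1,X_2$ be objects of a fusion category. Let $B_i^k$ be the set of classes of simple summands of $(\one\oplus X_i\oplus X_i^*)^{\otimes k}$ other than $\one$. We say that $X_1$ and $X_2$ are \textit{$k$-free} if
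\begin{equation*}
\Hom(\one,U_1\otimes\cdots\otimes U_n)=0
\end{equation*}
whenever $1\le n\le k$ and the $U_j$ are taken alternately from $B_1^k$ and $B_2^k$, starting with either. An object is called \textit{nontrivial} if it is not a multiple of $\one$.

Two fusion subcategories are $k$-free if the sums of their simple objects are. The simple objects of a free product $\mcC_1*\mcC_2$ are the alternating words in the nontrivial simple objects of the factors. Accordingly, we call $\mcC_1*\mcC_2$ \textit{residually finite} if, for every $k$, some fusion category contains $\mcC_1$ and $\mcC_2$ as $k$-free fusion subcategories. No construction of the free product itself will be needed.

We also use freeness in the sense of Voiculescu \cite{VDN}. Let $\mcM$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and call an element \textit{centered} if its trace is zero. Unital subalgebras $\mcM_1,\mcM_2$ are \textit{free} if every alternating product of centered elements from them is centered. In this case alternating products of centered elements of different lengths are orthogonal, and the $2$-norm of such a product is the product of the $2$-norms of its factors. For $x,x'\in\mcM_1$ and centered $y,y'\in\mcM_2$ one has
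\begin{equation}\label{FreeMoment}
\tau(xyx'y')=\tau(x)\tau(x')\tau(yy').
\end{equation}
Free projections $p,q$ with $\tau(p)+\tau(q)\le1$ satisfy $p\wedge q=0$ \cite[Section 3.6]{VDN}.

\subsection{Determinants}
For $a\in\mcM$, let $\rho_a$ be the spectral distribution of $a^*a$ with respect to $\tau$, and put
\begin{equation*}
\Lambda_\tau(a)=\int_{(0,\infty)}\log y\,d\rho_a(y)\in[-\infty,\infty).
\end{equation*}
Note that the atom at $0$ is omitted. The left and right supports of $a$ have the same trace $r$, which we call the \textit{rank} of $a$. For $a\ne0$, Jensen's inequality gives
\begin{equation}\label{Jensen}
\Lambda_\tau(a)=\Lambda_\tau(a^*)\le r\log\frac{\tau(a^*a)}{r},
\end{equation}
with equality on the right only if $a^*a$ is a multiple of a projection.

Suppose that the right support $q$ of $a$ equals the left support of $b$. Then $ab$ has the left support of $a$ and the right support of $b$, and
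\begin{equation}\label{Multiplicative}
\Lambda_\tau(ab)=\Lambda_\tau(a)+\Lambda_\tau(b).
\end{equation}
Indeed, polar decomposition reduces this to the injective elements $|a|$ and $|b^*|$ of $q\mcM q$. For these it is the multiplicativity of the Fuglede-Kadison determinant \cite{FK}, \cite[Proposition 2.5]{HS}.

\section{Frobenius-Schur indicators}

The indicator $\nu_n(W)$ of an object of a pivotal category was defined by Ng and Schauenburg \cite{NS1} as the trace of the rotation on $\Hom(\one,W^{\otimes n})$. Expressions for the second indicator as a sum over twists go back to Bantay \cite{Ban} in the modular case and to Bruillard \cite{Br} in the premodular case. For an arbitrary spherical fusion category and any object $W$, it is shown in \cite[Theorem 4.1]{NS2} that
\begin{equation}\label{TwistSum}
\nu_n(W)=\frac1{\dim\mcC}\sum_{Y\in\Irr\mcZ(\mcC)}\theta_Y^n\,d_Y\dim\Hom(F(Y),W)\qquad(n\ge1).
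\end{equation}
At $n=0$ the right side equals $d_W$, by \cite[Proposition 5.4]{ENO}. Throughout this section $\mcC$ is pseudo-unitary, and we extend $\nu_n$ linearly to $K(\mcC)\otimes\mbbC$.

For a finite group, the indicators of degree prime to the exponent all equal $\nu_1=\tau$. In general they are obtained from $\tau$ by conjugating the formal codegrees. The computation is close to that of the higher Gauss sums in \cite{NSW}.

\begin{proposition}\label{CoprimeIndicator}
Let $a,b$ be positive integers with $ab\equiv1\pmod e$. Then
\begin{equation*}
\nu_b=\sum_E\frac{\chi_E}{\sigma_a(f_E)}.
\end{equation*}
In particular $\nu_b$ is a tracial state. Its value on any object is a nonnegative integer.
\end{proposition}
\begin{proof}
Fix an object $W$, and let $v$ be the column vector with entries $v_Y=\dim\Hom(F(Y),W)$. By \eqref{Codegrees} and \eqref{Ostrik},
\begin{equation*}
v_Y=\tau(F(Y)W^*)=\sum_Es_{YZ_E}\,\chi_E(W^*).
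\end{equation*}
Thus $v=su$, where $u=\sum_E\chi_E(W^*)[Z_E]$. Since $tu=u$ and $t_{00}=1$, equations \eqref{TwistSum} and \eqref{Galois} give
\begin{equation}\label{Row}
\nu_b(W)=(st^bsu)_0=(\sigma_a(s)u)_0=\sum_E\frac{\chi_E(W^*)}{\sigma_a(f_E)}.
\end{equation}

We also have $\sigma_a(s)u=\sigma_a(s)s^{-1}v$. Hence $\nu_b(W)=\pm v_Y$, where the sign and the simple object $Y$ do not depend on $W$. The sign is $+$ because $\nu_b(\one)=1$. So $\nu_b(W)$ is a nonnegative integer, and the complex conjugate of \eqref{Row} is the stated formula. Its coefficients are positive, so $\nu_b$ is a tracial state.
\end{proof}

We define the \textit{averaged indicator} of $\mcC$ to be the faithful tracial state
\begin{equation*}
\bn=\frac1{\varphi(e)}\sum_{b\in(\mbbZ/e\mbbZ)^\times}\nu_b,
\end{equation*}
where $\varphi$ is Euler's function. It gives equal weight to Galois conjugate representations, which $\tau$ need not do.

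\begin{corollary}\label{FiniteDeterminant}
For every $x\in K(\mcC)$ we have $\Lambda_{\bn}(x)\ge0$.
\end{corollary}
\begin{proof}
By Proposition \ref{CoprimeIndicator}, $\bn=\sum_Ew_E\chi_E$, where $w_E>0$ is the average of the conjugates of $1/f_E$. Hence $w_{\sigma E}=w_E$. Let $p_E>0$ be the product of the nonzero eigenvalues of $x^*x$ on $E$, counted with multiplicity. Then $\Lambda_{\bn}(x)=\sum_Ew_E\log p_E$. Each $p_E$ is an algebraic integer, and $p_{\sigma E}=\sigma(p_E)$. So the product of the $p_E$ over a Galois orbit is a positive integer, and each orbit makes a nonnegative contribution to the sum.
\end{proof}

Most of the degrees $b$ occurring in $\bn$ may be very large. Nevertheless $\bn$ is controlled by the indicators of small degree, because \eqref{TwistSum} exhibits all the indicators as Fourier coefficients of one positive measure.

\begin{theorem}\label{Estimate}
If $\Hom(\one,W^{\otimes n})=0$ for $1\le n\le k$, then
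\begin{equation*}
0\le\bn(W)\le 2d_Wk^{-1/3}.
\end{equation*}
\end{theorem}
\begin{proof}
The lower bound is part of Proposition \ref{CoprimeIndicator}. For an $e^{\text{th}}$ root of unity $\zeta$, put
\begin{equation*}
m(\zeta)=\frac1{\dim\mcC}\sum_{\theta_Y=\zeta}d_Y\dim\Hom(F(Y),W).
\end{equation*}
Pseudo-unitarity gives $m(\zeta)\ge0$. By \eqref{TwistSum} and the hypothesis, $\sum_\zeta m(\zeta)=d_W$ and $\sum_\zeta m(\zeta)\zeta^n=0$ for $1\le|n|\le k$. Therefore
\begin{equation*}
(k+1)^2m(\zeta)\le\sum_\xi m(\xi)\Big|\sum_{j=0}^k(\xi/\zeta)^j\Big|^2=(k+1)d_W,
\end{equation*}
and so $m(\zeta)\le d_W/k$ for every $\zeta$.

Let $g(\zeta)$ be the average of $\zeta^b$ over $b\in(\mbbZ/e\mbbZ)^\times$. If $\zeta$ has order $n$, then $g(\zeta)=\mu(n)/\varphi(n)$, where $\mu$ is the M\"obius function. Consequently
\begin{equation*}
\sum_\zeta|g(\zeta)|^3\le\sum_{n\ge1}\frac{\mu(n)^2}{\varphi(n)^2}=\prod_{p\text{ prime}}\Big(1+\frac1{(p-1)^2}\Big)\le\exp\Big(\frac{\pi^2}6\Big)<8.
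\end{equation*}
H\"older's inequality now yields
\begin{equation*}
\bn(W)=\sum_\zeta m(\zeta)g(\zeta)\le d_W^{2/3}\Big(\sum_\zeta m(\zeta)|g(\zeta)|^3\Big)^{1/3}\le 2d_Wk^{-1/3}.\qedhere
\end{equation*}
\end{proof}

\section{Free products of fusion categories}

Our aim is to bound $k$ for $k$-free objects of bounded dimension. We argue by contradiction. Fix a real number $\Delta$, and suppose that for every $k\ge1$ we are given the following:
\begin{itemize}
\item[$(\star)$] a pseudo-unitary fusion category $\mcC^{(k)}$ and nontrivial $k$-free objects $X_1^{(k)},X_2^{(k)}$ of dimension at most $\Delta$, at least one of which has a non-invertible simple summand.
\end{itemize}
We pass to a limit in which the two objects are exactly free. Theorem \ref{Estimate} will force $\bn=\tau$ in this limit, so that Corollary \ref{FiniteDeterminant} applies to $\tau$. We then find a word with $\Lambda_\tau<0$.

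Fix a nonprincipal ultrafilter on the positive integers. Limits, and the phrase ``almost all $k$,'' refer to this ultrafilter. We work in the ultraproduct of the rings $K(\mcC^{(k)})$. For $i=1,2$, let $B_i$ consist of the classes of those sequences $(U^{(k)})$ for which there is an $r$, independent of $k$, such that $U^{(k)}$ lies in the set $B_i^r$ of $\mcC^{(k)}$ for almost all $k$. The sets $B_i$ are nonempty and closed under $*$. We call their elements \textit{letters}. A \textit{word} is a nonempty product of letters taken alternately from $B_1$ and $B_2$.

Each letter has bounded dimension. So a product of two letters has a bounded number of simple summands, and for $u,u'\in B_i$ we obtain
\begin{equation}\label{Letters}
u^*u'=\delta_{u,u'}+(\text{a finite sum of letters from }B_i).
\end{equation}
The ring $K$ generated by the letters is therefore spanned by $1$ and the words. By $(\star)$ some letter $u$ is \textit{non-invertible}, meaning that the sum in \eqref{Letters} is nonempty when $u'=u$.

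Every $x\in K$ is represented by a sequence $(x^{(k)})$ of bounded norm. The formulas $\tau(x)=\lim\tau(x^{(k)})$ and $\bn(x)=\lim\bn(x^{(k)})$ thus define tracial states on $K\otimes\mbbC$.

\begin{proposition}\label{Vanishing}
The trace $\tau$ vanishes on all words, and $\bn$ vanishes on all words of even length.
\end{proposition}
\begin{proof}
The first statement is immediate from $k$-freeness. If $w$ has even length $\ell$, then its first and last letters come from different sets $B_i$, so each power of $w$ is again a word. For almost all $k$, it follows that $\Hom(\one,(w^{(k)})^{\otimes n})=0$ for $1\le n\le k/\ell$. Since $w^{(k)}$ has bounded dimension, Theorem \ref{Estimate} gives $\bn(w^{(k)})\to0$.
\end{proof}

As with the infinite dihedral group, the case of two factors of rank 2 has to be treated separately. Much more precise information about this case is found in \cite{Liu}.

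\begin{proposition}\label{RankTwo}
At least one of $B_1$ and $B_2$ has two or more elements.
\end{proposition}
\begin{proof}
Suppose that $B_i=\{V_i\}$ for $i=1,2$. Then $V_i^*=V_i$ and $V_i^2=1+n_iV_i$, so $V_i^{(k)}$ generates a fusion category of rank 2 for almost all $k$. Ostrik's classification \cite{O2} shows that $n_i\in\{0,1\}$. Some letter is non-invertible, so we may assume that $n_1=1$. Put $V=V_1$. Put $V'=V_2$ if $n_2=1$, and $V'=V_2V_1V_2$ if $n_2=0$. In both cases $V'$ is self-adjoint, $V'^2=1+V'$, and $VV'$ is a word of even length.

We now work in one of the categories $\mcC^{(k)}$ in which these relations hold and $\tau(V)=\tau(V')=0$, and we drop the superscripts. Let $\gamma=\frac{1+\sqrt5}2$. We can write $V=1-\gamma+\sqrt5\,p$ for a projection $p$, and $\tau(V)=0$ gives $\tau(p)=\frac{5-\sqrt5}{10}$. The numbers $\chi_E(p)$ are integers. Hence $\sqrt5\in\mbbQ(\zeta_e)$ by \eqref{Codegrees} and \eqref{Ostrik}, and $\nu_b(p)=\sigma_a(\tau(p))$ by Proposition \ref{CoprimeIndicator}.

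For half of the residues $b$ we have $\sigma_a(\sqrt5)=-\sqrt5$. For these, $\nu_b(V)=1$, and in the same way $\nu_b(V')=1$. The elements $\gamma-V$ and $\gamma-V'$ are positive and $\nu_b$ is a positive trace, so
\begin{equation*}
0\le\nu_b\big((\gamma-V)(\gamma-V')\big)=1-\gamma+\nu_b(VV').
\end{equation*}
The integer $\nu_b(VV')$ is therefore at least $1$. It is nonnegative for the remaining residues, and so $\bn(VV')\ge\frac12$. This holds for almost all $k$, contradicting Proposition \ref{Vanishing}.
\end{proof}

The number of words of a given length therefore grows exponentially. This lets us average over conjugates, in the manner of Powers' proof that the reduced $C^*$-algebra of a free group has a unique trace \cite{Po}.

\begin{proposition}\label{TracesAgree}
We have $\bn=\tau$ on $K$.
\end{proposition}
\begin{proof}
Let $J_i$ be the span of the words that begin and end with a letter from $B_i$. If $w,w'$ are words of the same length that end in $B_i$, then induction on the length, using \eqref{Letters}, gives
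\begin{equation}\label{Reduction}
w^*w'\in\delta_{w,w'}+J_i.
\end{equation}
Here $\delta_{w,w'}=1$ when the two sequences of letters agree, and it is $0$ otherwise.

We claim that every word $w=u_1\cdots u_n$ satisfies
\begin{equation}\label{Linear}
\bn(w^*w)-1=\sum_{j=1}^n\big(\bn(u_j^*u_j)-1\big).
\end{equation}
For $n>1$ write $w=u_1v$, say with $u_1\in B_1$. Then $u_1^*u_1=1+x$, where $x$ is a sum of letters from $B_1$. Also $vv^*=1+c$ with $c\in J_2$, by \eqref{Reduction}. The product $xc$ is a combination of words of even length, so
\begin{equation*}
\bn(w^*w)=\bn(u_1^*u_1vv^*)=1+\bn(x)+\bn(c).
\end{equation*}
Since $\bn(c)=\bn(v^*v)-1$, the claim follows by induction.

Now let $V\in B_1$. By Proposition \ref{RankTwo} we can fix two letters from one of the sets $B_i$ and one letter from the other. These three letters form $2^L$ words of length $2L$ that end in $B_2$. For each such word $w$, put $b_w=wVw^*$. Equation \eqref{Reduction} and Proposition \ref{Vanishing} give
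\begin{equation*}
\bn(b_w)=\bn(Vw^*w)=\bn(V).
\end{equation*}
If $w\ne w'$, then $w^*w'$ and $w'^*w$ lie in $J_2$, and so
\begin{equation*}
\bn(b_w^*b_{w'})=\bn\big(V^*(w^*w')V(w'^*w)\big)=0.
\end{equation*}
Finally, write $w^*w=1+c$ with $c\in J_2$. Using \eqref{Letters} and Proposition \ref{Vanishing} again,
\begin{align*}
\bn(b_w^*b_w)&=\bn(V^*V)+\bn(VV^*c)+\bn(V^*Vc)+\bn(V^*cVc)\\
&=\bn(V^*V)+2\bn(c).
\end{align*}
By \eqref{Linear} this is at most $CL$, where $C$ does not depend on $L$ or $w$. The Cauchy-Schwarz inequality for $\sum_wb_w$ now reads
\begin{equation*}
\big(2^L\,\bn(V)\big)^2\le2^LCL.
\end{equation*}
Letting $L\to\infty$, we find $\bn(V)=0$. The same argument applies to $V\in B_2$.

It remains to treat a word $uvu'$ of odd length at least $3$, where $u$ and $u'$ are letters. By \eqref{Letters} and Proposition \ref{Vanishing},
\begin{equation*}
\bn(uvu')=\bn(u'uv)=\delta_{u'^*,u}\,\bn(v),
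\end{equation*}
which vanishes by induction on the length. So $\bn$ and $\tau$ both vanish on every word, and they agree at $1$.
\end{proof}

The elements of $K$ act boundedly in the GNS representation of $\tau$, because they are represented by sequences of bounded norm. Let $\mcM$ be the von Neumann algebra that they generate, and let $\mcM_i$ be the unital von Neumann subalgebra generated by $B_i$. Then $\tau$ extends to a faithful normal tracial state on $\mcM$. By Proposition \ref{Vanishing}, $\mcM_1$ and $\mcM_2$ are free. The next step is the semicontinuity argument used in the approximation of $L^2$-invariants \cite{Lu,Sch}.

\begin{proposition}\label{LimitDeterminant}
For every $x\in K$ we have $\Lambda_\tau(x)\ge0$.
\end{proposition}
\begin{proof}
Let $\rho^{(k)}$ be the spectral distribution of $x^{(k)*}x^{(k)}$ with respect to the averaged indicator of $\mcC^{(k)}$. These measures are supported in a common bounded interval. By Proposition \ref{TracesAgree} their moments converge to those of $\rho_x$, so they converge weakly to $\rho_x$.

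For $0<\epsilon<1$, define a continuous function by $h(y)=\log y$ for $y\ge\epsilon$ and $h(y)=(y/\epsilon)\log\epsilon$ for $0\le y\le\epsilon$. Then $h(0)=0$ and $h\ge\log$ on $(0,\infty)$. Corollary \ref{FiniteDeterminant} gives $\int h\,d\rho^{(k)}\ge0$, and hence $\int h\,d\rho_x\ge0$. Since $h\le0$ on $[0,\epsilon]$, we obtain $\int_{[\epsilon,\infty)}\log y\,d\rho_x\ge0$. Now let $\epsilon\to0$.
\end{proof}

To contradict this inequality, we need to know that compression by a free projection lowers the determinant without lowering the rank. For the rank we adapt the differentiation argument of Mai, Speicher, and Weber \cite{MSW}, using a deformation of the free product of the kind introduced in \cite{IPP}.

\begin{proposition}\label{Compression}
Let $p\in\mcM_1$ be a projection of trace $r>0$. Let $U\in\mcM_2$ have rank at least $r$, with $\tau(U)=0$ and $\tau(U^*U)=1$. Then the left and right supports of $pUp$ both equal $p$, and
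\begin{equation*}
\Lambda_\tau(pUp)\le r\log r.
\end{equation*}
The inequality is strict if $r<1$.
\end{proposition}
\begin{proof}
Put $a=pUp$. Let $q$ and $q'$ be the complements in $p$ of the right and left supports of $a$. Then $\tau(q)=\tau(q')$, and
\begin{equation}\label{Kernels}
pUq=aq=0,\qquad q'Up=q'a=0.
\end{equation}

Enlarge $\mcM$ by adjoining a centered self-adjoint unitary $z$ that is free from $\mcM$. For real $\epsilon$, the algebra $\exp(i\epsilon z)\mcM_1\exp(-i\epsilon z)$ is free from $\mcM_2$. So there is a trace preserving homomorphism $\alpha_\epsilon$ from $\mcM$ into the larger algebra that is conjugation by $\exp(i\epsilon z)$ on $\mcM_1$ and the identity on $\mcM_2$. As $\epsilon\to0$ we have $\|\alpha_\epsilon(x)-x\|_2\to0$ for $x$ in the algebra generated by $\mcM_1$ and $\mcM_2$. The same then holds for all $x\in\mcM$, since each $\alpha_\epsilon$ preserves the $2$-norm.

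By \eqref{Kernels}, $q'(\alpha_\epsilon(a)-a)\alpha_\epsilon(q)=0$. The map $\epsilon\mapsto\alpha_\epsilon(a)$ is differentiable in the operator norm. Dividing by $i\epsilon$ and letting $\epsilon\to0$, we get
\begin{equation*}
q'\big([z,p]Up+pU[z,p]\big)q=0.
\end{equation*}
In view of \eqref{Kernels}, this says that $q'Uzq=q'zUq$. Equation \eqref{FreeMoment} shows that $x\otimes y\mapsto xzy$ preserves the $2$-norm on the algebraic tensor product $\mcM\otimes\mcM$. Hence
\begin{equation*}
q'U\otimes q=q'\otimes Uq.
\end{equation*}

Suppose that $q\ne0$. Applying $\tau$ to the first factor shows that $Uq$ is a scalar multiple of $q$. The scalar is $0$, because $pUq=0$ and $pq=q$. Thus $q\le p\wedge f$, where $f\in\mcM_2$ is the kernel projection of $U$. However, $p$ and $f$ are free and $\tau(p)+\tau(f)\le1$, so $p\wedge f=0$. This contradiction shows that $q=q'=0$.

Therefore $a$ has rank $r$. By \eqref{FreeMoment}, $\tau(a^*a)=\tau(pU^*pU)=r^2$. So \eqref{Jensen} gives $\Lambda_\tau(a)\le r\log r$, with equality only if $a^*a=rp$. Suppose that $r<1$, and put $p_0=p-r\ne0$. Then
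\begin{equation*}
a^*a-rp=p_0U^*p_0Up_0+y,
\end{equation*}
where $y$ is a combination of $1$ and of alternating products of at most four centered elements. The first term is nonzero and orthogonal to $y$. Hence $a^*a\ne rp$.
\end{proof}

\begin{proposition}\label{NegativeWord}
There is a word $w$ with $\Lambda_\tau(w)<0$.
\end{proposition}
\begin{proof}
Choose one letter from each of $B_1$ and $B_2$, at least one of them non-invertible. Invertible letters have rank $1$. After exchanging the indices if necessary, we may therefore name the two letters $V\in B_1$ and $U\in B_2$, so that $V$ is non-invertible and its rank $r$ is at most the rank of $U$. Let $p,p'\in\mcM_1$ be the right and left supports of $V$. Since $\tau(V^*V)=1$, equation \eqref{Jensen} and Proposition \ref{Compression} give
\begin{equation*}
\Lambda_\tau(V)\le-r\log r,\qquad\Lambda_\tau(pUp)\le r\log r,\qquad\Lambda_\tau(p'Up')\le r\log r.
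\end{equation*}
If $r<1$, the last two inequalities are strict. If $r=1$, the first is strict, because $V^*V-1$ is a nonempty sum of letters and so has nonzero $2$-norm. In either case
\begin{equation*}
\lambda:=2\Lambda_\tau(V)+\Lambda_\tau(pUp)+\Lambda_\tau(p'Up')<0.
\end{equation*}

Now consider the words
\begin{equation*}
w_n=(VUV^*U)^nV=\big(V\,(pUp)\,V^*\,(p'Up')\big)^nV.
\end{equation*}
In the last product the right support of each factor is the left support of the next, by Proposition \ref{Compression}. Equation \eqref{Multiplicative} gives $\Lambda_\tau(w_n)=\Lambda_\tau(V)+n\lambda$, which is negative for large $n$.
\end{proof}

\begin{remark}
When $r=1$ this is Burnside's proof that a nonlinear irreducible character of a finite group has a zero. In general the zeros of $V$ allow $\Lambda_\tau(V)$ to be as large as $-r\log r$. Each compression by a free projection loses more than this amount.
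\end{remark}

Propositions \ref{LimitDeterminant} and \ref{NegativeWord} are incompatible, so $(\star)$ cannot hold for every $k$. This leads to our main result.

\begin{theorem}\label{Main}
\
\begin{enumerate}
\item For every $\Delta$ there is an integer $k(\Delta)$ with the following property. If $X_1$ and $X_2$ are nontrivial $k(\Delta)$-free objects of dimension at most $\Delta$ in a pseudo-unitary fusion category, then both are direct sums of invertible objects.
\item Let $\mcC_1$ and $\mcC_2$ be pseudo-unitary fusion categories of rank at least $2$. Then $\mcC_1*\mcC_2$ is residually finite if and only if $\mcC_1$ and $\mcC_2$ are both pointed.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is the failure of $(\star)$ for some $k$.

For (2), suppose that a fusion category $\mcC$ contains $\mcC_1$ and $\mcC_2$ as $k$-free subcategories. We may assume that they generate $\mcC$, and we claim that $\mcC$ is then pseudo-unitary. Let $\tilde\mcC$ be the sphericalization of $\mcC$ \cite[Remark 3.1 and Proposition 5.14]{ENO}. Each simple object of $\mcC$ has two simple lifts to $\tilde\mcC$, whose dimensions are the two square roots of its squared norm. Let $X$ be the sum of the lifts of positive dimension of the simple objects of $\mcC_1$ and $\mcC_2$. Then $d_X=\FPdim(X)$. Let $\mcD\subset\tilde\mcC$ be the fusion subcategory generated by $X$. The fusion matrix of $X$ in $\mcD$ is irreducible, and the vector of dimensions is an eigenvector for its Frobenius-Perron eigenvalue. Hence $d=\FPdim$ on $\mcD$. Every simple object of $\mcC$ has a lift in $\mcD$, which proves the claim. If $k$ is large enough, (1) now shows that $\mcC_1$ and $\mcC_2$ are pointed.

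Conversely, let $\mcC_i=\Vect_{G_i}^{\omega_i}$, and fix $k$. Since $G_1*G_2$ is residually finite, it has a finite quotient $\Gamma$ in which no reduced word of length between $1$ and $k$ becomes trivial. We can choose $\Gamma$ so that the map $G_1*G_2\to G_1\times G_2$ factors through it. Let $\omega$ be the pullback of $\omega_1\times\omega_2$ to $\Gamma$. Its restriction to $G_i$ is $\omega_i$, so $\Vect_\Gamma^\omega$ contains $\mcC_1$ and $\mcC_2$ as $k$-free subcategories.
\end{proof}

\section{Subfactors and Hopf algebras}

Let $N\subsetneq P\subsetneq M$ be $\mathrm{II}_1$ factors with $[M:N]<\infty$, and consider the $P$-$P$ bimodules
\begin{equation*}
A=L^2(M),\qquad B=L^2(P)\otimes_NL^2(P).
\end{equation*}
The composition is free when $A$ and $B$ are $k$-free for all $k$. We say that it is of \textit{group type} if $A$ and $B$ are sums of invertible bimodules, as they are for the inclusions $P^H\subset P\subset P\rtimes K$ of \cite{BH}.

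\begin{corollary}\label{Subfactors}
Suppose that $N\subset M$ has finite depth and index at most $\Delta$. If $A$ and $B$ are $k(\Delta)$-free, then the composition is of group type.
\end{corollary}
\begin{proof}
Both $A$ and $B$ are self-dual and contain the unit. So every simple object in the category that they generate is a summand of some $(B\otimes A)^{\otimes n}\otimes B$. It is therefore a summand of $L^2(P)\otimes_NW\otimes_NL^2(P)$, where $W$ is one of the finitely many simple $N$-$N$ bimodules generated by $L^2(M)$. Thus $A$ and $B$ generate a unitary fusion category. Their dimensions are $[M:P]$ and $[P:N]$, and Theorem \ref{Main} applies.
\end{proof}

The standard invariant of $N\subset M$ always contains the Fuss-Catalan algebras \cite{BJ1}, which are spanned by noncrossing pairings with strings of two colors. When both indices equal $2$, the finite dihedral groups give finite depth subfactors that agree with the Fuss-Catalan algebras to any prescribed depth. This happens for no other pair of indices.

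\begin{corollary}
For every $\Delta$ there is an $n$ with the following property. Suppose that $N\subset M$ has finite depth and index at most $\Delta$, and that its $n$-box space $N'\cap M_{n-1}$ is spanned by Fuss-Catalan diagrams. Then $[M:P]=[P:N]=2$.
\end{corollary}
\begin{proof}
Let $k=k(\Delta)$ and $n=2k^2$. Frobenius reciprocity identifies the $n$-box space with $\Hom(\one,(A\otimes B)^{\otimes n})$. Any product of at most $n$ copies of $A$ and $B$ is a retract of $(A\otimes B)^{\otimes n}$ by means of cups and caps. So its invariants are also spanned by noncrossing pairings.

In particular $\End(A^{\otimes k})$ and $\End(B^{\otimes k})$ are spanned by Temperley-Lieb diagrams. The nontrivial simple summands of $A^{\otimes k}$ and $B^{\otimes k}$ are thus given by Jones-Wenzl projections. Consider an alternating product of at most $k$ of these. Any noncrossing pairing joins two adjacent points of the same color. These points belong to a single Jones-Wenzl projection, which annihilates the pairing. Hence $A$ and $B$ are $k$-free.

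Each of $A$ and $B$ is the sum of the unit and one simple object. By Corollary \ref{Subfactors} these simple objects are invertible, so both indices equal $2$.
\end{proof}

Finally, the free product $H_1*H_2$ of two Hopf algebras is again a Hopf algebra; see \cite{Wa} for the case of compact quantum groups. Theorem \ref{Main} singles out the group algebras among the semisimple Hopf algebras.

\begin{corollary}
Let $H_1$ and $H_2$ be finite dimensional semisimple Hopf algebras over $\mbbC$ of dimension greater than $1$. The following are equivalent.
\begin{enumerate}
\item For each finite dimensional subspace of $H_1*H_2$, some Hopf algebra map to a finite dimensional semisimple Hopf algebra is injective on that subspace.
\item $H_1$ and $H_2$ are group algebras.
\end{enumerate}
\end{corollary}
\begin{proof}
Residual finiteness of a free product of finite groups shows that (2) implies (1).

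Assume (1), and choose $\pi:H_1*H_2\to L$ injective on the span of all products of at most $k$ elements of $H_1\cup H_2$. Then the categories of finite dimensional $H_i$-comodules are fusion subcategories of the category of finite dimensional $L$-comodules. Let $U_1,\ldots,U_n$, with $1\le n\le k$, be nontrivial simple comodules taken alternately over $H_1$ and $H_2$. The coefficient space of $U_1\otimes\cdots\otimes U_n$ in $H_1*H_2$ is the product of the coefficient spaces of the $U_j$. By the normal form for a free product of algebras, it does not contain $1$. Its image under $\pi$ does not contain $1$ either, so $U_1\otimes\cdots\otimes U_n$ has no nonzero $L$-coinvariants.

The two comodule categories are therefore $k$-free. Since $k$ is arbitrary, they are pointed by Theorem \ref{Main}. So each $H_i$ is spanned by its grouplike elements.
\end{proof}

\end{document}
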